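\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\noindent{\bf Proof:\/}}{\hfill $\Box$\vskip 0.1in}
\newcommand{\opt}{{\sf opt}}
\newcommand{\pos}{{\sf pos}}
\newcommand{\risk}{{\sf risk}}
\newcommand{\head}{{\sf head}}
\newcommand{\tail}{{\sf tail}}

\begin{document}

\title{Approximating directed subset $k$-connectivity problems \\ with polynomial dependence on $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the {\sf Rooted Subset $k$-Connectivity} problem, also called $k$-connected directed Steiner tree,
one seeks a cheapest subgraph of an $n$-node directed graph in which every terminal has $k$ disjoint paths to a given root.
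In {\sf Subset $k$-Connectivity} such paths are required between all pairs of terminals.
For general directed graphs, non-trivial ratios have been published only for $k \leq 2$.
We prove that when $k$ is part of the input, for every $\epsilon>0$ both problems admit ratio
$$(2k)^{O(1/\epsilon^3)} \cdot n^\epsilon$$
by a randomized algorithm that runs in time $n^{O(1/\epsilon^2)}$, for edge-costs and for node-costs.
Thus the ratio $O(n^\epsilon)$, which is the best known in polynomial time for {\sf Directed Steiner Tree} (the case $k=1$),
is achievable in polynomial time for every $k=n^{o(1)}$.
In the same range we obtain ratio $n^{o(1)}$ in quasi-polynomial time.
When $k$ is polynomial in $n$, the problems are known to be {\sf Label-Cover} hard.
\end{abstract}

\section{Introduction} \label{s:intro}

Unless stated otherwise, graphs are directed.
The input graph $G=(V,E)$ has $n$ nodes and $n^{O(1)}$ edges, possibly parallel, and costs are non-negative.
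We study the following two problems.

\vspace{0.2cm}

\noindent
{\sf Rooted Subset $k$-Connectivity} \\
{\em Instance:} \ A graph $G$ with edge/node-costs, a root $s$, terminals $T \subseteq V \setminus \{s\}$, and an integer $k$. \\
{\em Objective:} Find a cheapest subgraph that has $k$ internally-disjoint $ts$-paths for each $t \in T$.

\vspace{0.2cm}

\noindent
{\sf Subset $k$-Connectivity} \\
{\em Instance:} \ A graph $G$ with edge/node-costs, terminals $T \subseteq V$, and an integer $k$. \\
{\em Objective:} Find a cheapest subgraph that has $k$ internally-disjoint $uv$-paths for all distinct $u,v \in T$.

\vspace{0.2cm}

For $k=1$ the rooted problem is {\sf Directed Steiner Tree}.
Its best known ratios are $O(|T|^\epsilon)$ in polynomial time \cite{Z,CC}
and $O(\log^2|T|/\log\log|T|)$ in quasi-polynomial time \cite{GLL}.
For arbitrary $k$, one min-cost flow computation per terminal gives ratio $|T|$.
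Nutov \cite{N-subs} showed that when $|T|>k$ and $k$ is not too close to $|T|$,
the augmentation version of {\sf Subset $k$-Connectivity} admits essentially the best ratios known for the rooted version.
For undirected graphs this gives strong bounds.
For directed graphs, the only rooted ratio available to his reduction was $|T|$.

Improving on $|T|$ for $k=2$ was posed as an open problem by Feldman, Kortsarz, and Nutov \cite{FKN}.
Grandoni and Laekhanukit \cite{GL} solved it, with ratio $O(|T|^\epsilon \log n)$ in polynomial time
and a polylogarithmic ratio in quasi-polynomial time.
They decompose a solution into two trees whose paths from each terminal are disjoint,
and they point out that such a decomposition need not exist for $k \geq 3$.
For larger $k$, Laekhanukit \cite{L16} obtained ratio $O(D k^{D-1} \log n)$ in time $n^{O(D)}$,
provided that the paths of an optimal solution have at most $D$ edges.
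To the best of our knowledge, no non-trivial ratio for general graphs has been published for any $k \geq 3$; see \cite{LCLZ}.

On the negative side, the rooted problem is {\sf Label-Cover} hard \cite{CLNV}
and is hard to approximate within $k^{1/2-\epsilon}$ \cite{L14}.
In the latter reduction, $k$ is the maximum degree of the {\sf Label-Cover} instance.
So two obstacles are visible: the factor $n^\epsilon$ of {\sf Directed Steiner Tree}, and a factor polynomial in $k$.
We show that there is no further obstacle, and that the exponent of the running time need not depend on $k$.

\begin{theorem} \label{t:main}
For every integer $i \geq 1$, {\sf Rooted Subset $k$-Connectivity} and {\sf Subset $k$-Connectivity} on directed graphs
admit a randomized algorithm that runs in time $n^{O(i^2)}$ and with high probability achieves ratio
$$(2k)^{O(i^3)} \cdot n^{1/i} \ ,$$
for both edge-costs and node-costs. The hidden constants are absolute.
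For edge-costs, the same holds if the paths are only required to be edge-disjoint.
\end{theorem}

Substituting $i=\lceil 2/\epsilon \rceil$ and $i=\lceil (\log n/\log 2k)^{1/4} \rceil$ gives the following.

\begin{corollary} \label{c:main}
Both problems admit the following ratios on directed graphs.
\begin{itemize}
\item[{\em (i)}]
$O(n^\epsilon)$ in polynomial time, for any fixed $\epsilon>0$ and all $k \leq n^\delta$, where $\delta=\Omega(\epsilon^4)$.
\item[{\em (ii)}]
$2^{O(\log^{3/4} n \, \log^{1/4} 2k)}$ in time $n^{O(\sqrt{\log n})}$. This ratio is $n^{o(1)}$ whenever $k=n^{o(1)}$.
\end{itemize}
\end{corollary}

We have not tried to optimize the exponents, and for $k \leq 2$ the ratios in \cite{CC,GLL,GL} are better than ours.
We do not know whether a ratio polynomial in $k$ and $\log n$ is possible in quasi-polynomial time.

Liao, Chen, Laekhanukit, and Zhang \cite{LCLZ} state a hardness bound of $\Omega(2^{k/2}/k)$ for the rooted problem.
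A bound in terms of $k$ alone is compatible with Theorem~\ref{t:main}.
However, their reduction is described as mapping {\sf Label-Cover} of degree $\Delta$ to instances with $k=O(\log \Delta)$ while preserving the optimum.
Together with Theorem~\ref{t:main}, this would give ratio $O(n^\epsilon)$ for {\sf Label-Cover}, which is not believed possible.
That reduction associates the terminals with the leaves of a tree that has exponentially many (in $k$) leaves,
whereas the proof of Lemma~\ref{l:exchange} below shows that minimum cuts can single out fewer than $2k$ nodes from one another.
We therefore doubt the soundness of that reduction, though we have not located a specific faulty step.
Our proofs do not depend on this matter.

The proof of Theorem~\ref{t:main} has two main parts.
First, we use linear algebra to replace an optimal solution by a cheap collection of precomputed shortest paths,
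such that a typical terminal can bypass a typical cut using few of these paths.
Second, we find a comparable collection by repeated calls to a {\sf Directed Steiner Tree} algorithm.
The difficulty is that a path chosen to bypass one cut may run into another, or may end on its wrong side.
We handle the first event by counting, and the second by an uncrossing argument.

Some other related results are as follows.
For $T=V \setminus \{s\}$ the rooted problem is polynomially solvable \cite{FT},
and for $T=V$ a constant ratio for {\sf Subset $k$-Connectivity} was recently obtained by Belgi and Nutov \cite{BN}.
The rooted problem admits a polylogarithmic ratio on quasi-bipartite graphs \cite{CLWZ,N-qb},
and ratio $O(k|V \setminus T| \log |T|)$ when no path can pass through a terminal \cite{CKN}.
On undirected graphs with edge-costs it admits ratio $O(k \log k)$ \cite{N-focs}.

\section{Proof of Theorem~\ref{t:main}} \label{s:main}

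We work with the following problem, where $\ell=k-1$.

\vspace{0.2cm}

\noindent
{\sf Rooted Augmentation} \\
{\em Instance:} \ A graph $G=(V,E)$ with edge-costs $c$, a root $s$, terminals $T$,
and an edge-set $J \subseteq E$ of cost zero that has $\ell$ edge-disjoint $ts$-paths for each $t \in T$. \\
{\em Objective:} Find a cheapest $I \subseteq E$ such that $J \cup I$ has $k$ edge-disjoint $ts$-paths for each $t \in T$.

\vspace{0.2cm}

The next reduction is standard.

\begin{proposition} \label{p:standard}
If {\sf Rooted Augmentation} admits ratio $\rho$ for all requirements up to $k$,
then the problems in Theorem~\ref{t:main} admit ratio $2k^2\rho$.
\end{proposition}
\begin{proof}
For the rooted problem with edge-disjoint paths, $k$ successive augmentations give ratio $k\rho$.
For internally-disjoint paths, replace each node $v$ by an edge $v^{in}v^{out}$ that carries the cost of $v$,
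and use the terminals $t^{out}$ and the root $s^{in}$.
The costs of $s$ and of the terminals are paid by every solution, and may be set to zero.

For {\sf Subset $k$-Connectivity}, choose $\min\{k,|T|\}$ terminals as roots.
For each, solve the rooted problem in $G$ and in the reverse of $G$, and take the union of the solutions.
Pairs that contain a root have the required paths.
If $u,v \in T$ are not roots, then after deleting fewer than $k$ edges and nodes other than $u,v$, some root $s$ remains,
and so do a $us$-path and an $sv$-path. Feasibility follows from Menger's Theorem.
\end{proof}

Fix a feasible instance of {\sf Rooted Augmentation} with optimal value $\opt$.
We may assume that $G$ has no loops and that no edge leaves $s$.

\begin{definition}
A {\em demand} is a pair $\sigma=(t_\sigma,S_\sigma)$ with $t_\sigma \in T$, $S_\sigma \subseteq J$, and $|S_\sigma|=\ell$,
such that $J \setminus S_\sigma$ has no $t_\sigma s$-path.
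An edge-set $I$ {\em serves} $\sigma$ if $(J \cup I) \setminus S_\sigma$ has a $t_\sigma s$-path.
\end{definition}

An edge-set is feasible exactly when it serves all demands.
There may be $n^{\Theta(k)}$ demands, so we first show that it suffices to handle short lists.
The argument adapts the method of Kakade, Kalai, and Ligett \cite{KKL} for playing a game with an approximation oracle.

\begin{lemma} \label{l:list}
Suppose that an algorithm ${\cal A}$, given a list of $n^{O(1)}$ demands and $\tau>0$, returns an edge-set of cost at most $\beta\tau$,
which with high probability serves the whole list if $\tau \geq \opt$.
Then $n^{O(1)}$ calls to ${\cal A}$ give, with high probability, ratio $O(k^5 \beta \log n)$ for {\sf Rooted Augmentation}.
\end{lemma}
\begin{proof}
The largest optimum for a single terminal is within a factor $|T|$ of $\opt$.
The case $\opt=0$ is trivial, so by trying $O(\log n)$ values we may assume that $0<\opt \leq \tau \leq 2\,\opt$.
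If $\ell=0$ we list all demands, so let $\ell \geq 1$.

For each $t \in T$ fix $\ell$ edge-disjoint $ts$-paths in $J$.
Call $X \subseteq V \setminus \{s\}$ {\em $t$-tight} in $J \cup I$ if $t \in X$ and exactly $\ell$ edges of $J \cup I$ leave $X$.
These sets are closed under union and intersection, and each fixed path of $t$ leaves such a set once and never returns.
A {\em triple} $(t,e,f)$ consists of a terminal and two edges, possibly equal, on its fixed paths.
Let $m$ be the number of triples.
Define $z^I \in \{0,1\}^m$ by setting $z^I(t,e,f)=1$ if no $t$-tight set in $J \cup I$ contains $\tail(e)$ and omits $\head(f)$.
For a vector $y \in \mathbb{R}^m$ and a demand $\sigma$ let
$$y[\sigma]=\sum_{e,f \in S_\sigma} y(t_\sigma,e,f) \ .$$

We claim that $I$ serves $\sigma=(t,S)$ if and only if $z^I[\sigma] \geq 1$.
If $I$ does not serve $\sigma$, then $S$ is the set of edges leaving some $t$-tight set, so $z^I[\sigma]=0$.
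Conversely, if $z^I[\sigma]=0$, then for all $e,f \in S$ some $t$-tight set $X_{ef}$ contains $\tail(e)$ and omits $\head(f)$.
The $t$-tight set $\bigcup_e \bigcap_f X_{ef}$ is left by all $\ell$ edges of $S$, and hence by no other edge. So $I$ does not serve $\sigma$.

Let ${\cal P}$ be the polytope of vectors $y \in [0,1]^m$ for which $y(t,e,f)$ does not decrease
when $e$ moves forward on its path or $f$ moves backward on its path. Every $z^I$ lies in ${\cal P}$.
Let $\eta=1/(2\ell^2)$. We {\em test} a vector $y \in {\cal P}$ as follows.
For each $t$ separately, add to $J$ an edge of infinite capacity from $\tail(e)$ to $\head(f)$ whenever $y(t,e,f) \geq \eta$,
and compute a minimum $ts$-cut. A cut of value $\ell$ gives a demand $\sigma$ with $y[\sigma]<1/2$.
If there is no such cut, then every $t$-tight set in $J$ is left by an added edge,
and monotonicity gives $y[\sigma] \geq \eta$ for all demands $\sigma$. In this case $y$ {\em passes} the test.

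Start with the vector $g=0$ and perform $P=48m\ell^6$ rounds.
A round starts with an empty list.
Let $y$ minimize $\phi(y)=\langle g,y \rangle+\|y\|^2$ over the vectors in ${\cal P}$ with $y[\sigma] \geq 1$ for all listed $\sigma$.
This convex quadratic program is feasible, because of the all-ones vector.
While $y$ fails the test, add the demand found to the list and recompute $y$.
When $y$ passes, use ${\cal A}$ to get a set $I$ that serves the list, and set $g \gets g+y-z^I$.

Since $z^I$ is feasible for the last program, $\phi(y) \leq \phi(z^I)$, and thus $\langle g,y-z^I \rangle \leq m$.
Hence $\|g\|^2$ grows by at most $3m$ per round, and always $\|g\| \leq \sqrt{3mP}$.
Each added demand moves the minimizer by at least $1/(2\ell)$, so by strong convexity it raises the minimum by at least $1/(4\ell^2)$.
The lists therefore have size $n^{O(1)}$.

For every demand $\sigma$, the sum of $z^I[\sigma]$ over all rounds is at least $P\eta-\ell\sqrt{3mP}=P\eta/2$.
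As $z^I[\sigma] \leq \ell^2$, at least a $1/(4\ell^4)$ fraction of the $P$ computed sets serve $\sigma$.
There are at most $|T||E|^\ell$ demands, so the union of $O(\ell^5 \log n)$ of these sets, chosen at random, is feasible with high probability.
\end{proof}

From now on fix $\tau>0$ and a list of $N=n^{O(1)}$ demands; ``demand'' will mean a member of this list.
We may assume that $2 \leq i \leq \log_2 n$. Set
\begin{equation} \label{e:par}
L=i^2, \quad M=N+|E|+|T|+k+L, \quad q=\lceil M^{1/L} \rceil, \quad Q=\lceil C(4k)^{L+1}L^5 q \ln M \rceil \ ,
\end{equation}
where $C$ is a sufficiently large absolute constant. Note that $Q=(2k)^{O(i^2)} n^{O(1/i^2)}$.
If $N<Q$, then one shortest path per demand serves the list at cost at most $Q \cdot \opt$
(paths of cost above $\tau$ are rejected). So assume that $Q \leq N$.

We now define an auxiliary graph whose edges represent paths of $G$. We call its nodes {\em hubs} and its edges {\em links}.

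\begin{definition} \label{d:hub}
In a {\em hub graph}, each hub $x$ has a {\em position} $\pos(x) \in V$ and a {\em class} $(r,j)$,
where $q^{-L} \leq r \leq 1$ and $1 \leq j \leq N$.
Each link $\alpha=xy$ represents a path of $G$, possibly empty, from $\pos(x)$ to $\pos(y)$, and $c(\alpha)$ is the cost of this path.
The link is {\em blocked} for $\sigma$ if the path has an edge in $S_\sigma$,
and $\risk(\alpha)$ is the fraction of the demands for which it is blocked. We require the following.
\begin{itemize}
\item[{\em (H1)}] There are at most $Q$ classes, and at most $Q/r$ hubs have class $(r,j)$.
\item[{\em (H2)}] A link that leaves a hub of class $(r,j)$ has risk at most $Qr$.
\end{itemize}
\end{definition}

\begin{definition} \label{d:routing}
A {\em routing} in a hub graph assigns a {\em route} to each of at least $N/2$ demands.
The route of $\sigma$ is a simple path with at most $Q$ hubs, from a hub in position $t_\sigma$ to a hub in position $s$,
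with no link blocked for $\sigma$. The union $R$ of the routes must satisfy the following.
\begin{itemize}
\item[{\em (R1)}] The links of $R$ have total cost at most $Q\tau$, and at most $Q$ of them leave any hub.
\item[{\em (R2)}] A hub of $R$ of class $(r,j)$ lies on at least $j$ and on fewer than $2j$ routes.
\end{itemize}
\end{definition}

The next two sections prove the following two theorems.

\begin{theorem} \label{t:hubs}
A randomized polynomial-time algorithm computes a hub graph of size $M^{O(1)}$
which, if $\tau \geq \opt$, has a routing with probability at least $3/4$.
\end{theorem}

\begin{theorem} \label{t:serve}
Given a hub graph of size $M^{O(1)}$, one can compute in time $M^{O(L)}$ an edge-set of cost at most $Q^{20i+38}\tau$
which, if the hub graph has a routing, serves at least $N/8$ demands.
\end{theorem}

To deduce Theorem~\ref{t:main}, apply these two theorems $O(\log n)$ times, each time to the list of demands not yet served.
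This gives an algorithm ${\cal A}$ as in Lemma~\ref{l:list}, with running time $n^{O(i^2)}$ and
$$\beta=O(Q^{20i+38}\log n)=(2k)^{O(i^3)} n^{O(1/i)} \ .$$
The factors lost in Lemma~\ref{l:list} and Proposition~\ref{p:standard} are absorbed by this expression.
Replacing $i$ by a constant multiple of $i$ gives the ratio claimed.

\section{Proof of Theorem~\ref{t:hubs}} \label{s:hubs}

Add to $G$ a {\em start loop} $e_t$ at every terminal $t$, and $k$ loops at $s$ called {\em sinks}, all of cost zero.
In this section loops count as edges. Let
$$\pi(e)=\frac{|\{\sigma: e \in S_\sigma\}|}{kN}, \qquad D_a=q^{a-L} \ \ (0 \leq a \leq L), \qquad \lambda=\ln(8LM^2) \ .$$
The values $\pi(e)$ sum to at most $1$, and a link whose path is $P$ has risk at most $k\pi(P)$.

Let $U_0$ be the set of all edges and let $U_L=\emptyset$.
For $0<a<L$, put each edge $e$ into $U_a$ independently with probability $\min\{1,\lambda\pi(e)/D_a\}$.
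We have $|U_0| \leq M \leq 1/D_0$, so by Markov's inequality, with probability at least $7/8$,
\begin{equation} \label{e:size}
|U_a| \leq 8L\lambda/D_a \qquad \mbox{for all } a \ .
\end{equation}
If (\ref{e:size}) fails we return the empty hub graph.
Otherwise, the hubs are the tuples $(e,a,b,j)$ where $0 \leq a,b<L$, $e \in U_a$, and $j \leq N$ is a power of $2$.
Such a hub has position $\tail(e)$ and class $(D_a,j)$.
To define the links that leave it, give each edge $e'$ the length
$$\frac{\pi(e')}{D_{a+1}}+\frac{c(e')}{\tau D_{b+1}} \ .$$
To every hub whose first coordinate is $f$ there are up to two links.
\begin{itemize}
\item
A {\em jump} represents a shortest path from $\tail(e)$ to $\tail(f)$, and is present if this path has length at most $2$.
The path depends only on $e,f,a,b$, and is empty if the two tails coincide.
\item
A {\em step} represents the single edge $e$ (the empty path if $e$ is a loop).
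It is present if $\head(e)=\tail(f)$ and $e$ has length at most $2$.
\end{itemize}
Each of these links has risk at most $2kD_{a+1}=2kqD_a$ and cost at most $2\tau D_{b+1}$.
Together with (\ref{e:par}) and (\ref{e:size}), this gives (H1) and (H2).

It remains to show that a routing is likely to exist; the rest of this section is not part of the algorithm.
Let $H$ consist of $J$, an optimal solution, and the loops, so $c(H) \leq \tau$.
For $e,f \in H$, call $f$ a {\em successor} of $e$ if $\head(e)=\tail(f)$, $e$ is not a sink, and $f$ is not a start loop.

The following lemma gives every demand a measure of progress towards the root.
Its point is part~(iii): from any set of options, the same $k$ options are good enough for all demands.
The vectors in the proof are those of a generic linear network code \cite{KM,CLL}; see also \cite{LLW}.
The basis in part~(iii) is a barycentric spanner \cite{AK}.

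\begin{lemma} \label{l:height}
There are functions $h_\sigma:H \rightarrow \mathbb{R}_{\geq 0}$, one for each demand, such that:
\begin{itemize}
\item[{\em (i)}] $h_\sigma(e_{t_\sigma})>0$, and $h_\sigma(e)=0$ for all $e \in S_\sigma$.
\item[{\em (ii)}] If $e$ is not a sink and $h_\sigma(e)>0$, then $e$ has a successor $f$ with $h_\sigma(f) \geq 2k \cdot h_\sigma(e)$.
\item[{\em (iii)}] Every non-empty $F \subseteq H$ has a subset $B(F)$ of at most $k$ edges such that
$\max_{f \in B(F)} h_\sigma(f) \geq \frac{1}{k}\max_{f \in F} h_\sigma(f)$ for all $\sigma$.
\end{itemize}
\end{lemma}
\begin{proof}
Assign the $k$ unit vectors of $\mathbb{R}^k$ to the sinks.
For every other $e \in H$ require that $z_e=\sum_f \mu_{ef}z_f$, where $f$ ranges over the successors of $e$
and $0<\mu_{ef}<1/(2k|H|)$. The row sums of the matrix $\mu$ are below $1$, so this linear system has a unique solution.

Fix $t \in T$ and $k$ edge-disjoint $ts$-paths in $H$, and extend each path by its own sink.
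The determinant of the vectors of their first edges is a rational function of $\mu$.
It is not identically zero: if $\mu_{ef}=1$ for consecutive edges of these paths and $\mu_{ef}=0$ otherwise,
then $\mu$ is nilpotent and these vectors are the unit vectors.
So we can choose the coefficients in the permitted range such that, for all $t$, the vectors of the successors of $e_t$ span $\mathbb{R}^k$.
The coefficients $\mu_{e_tf}$ affect no vector other than $z_{e_t}$.
We can therefore choose them so that $z_{e_t}$ lies in none of the finitely many proper subspaces
spanned by the sets $\{z_e:e \in S_\sigma\}$.

Let $\varphi_\sigma$ be a linear functional that vanishes on $\{z_e:e \in S_\sigma\}$ but not on $z_{e_{t_\sigma}}$,
and let $h_\sigma(e)=|\varphi_\sigma(z_e)|$. Then (i) holds, and (ii) follows from $\sum_f \mu_{ef} \leq 1/(2k)$.
For (iii), let $B(F)$ correspond to a basis of the span of $\{z_f:f \in F\}$ that has maximum volume among bases formed from these vectors.
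(If they are all zero, take any one edge.)
By Cramer's rule, each $z_f$ with $f \in F$ is a combination of this basis with coefficients in $[-1,1]$.
\end{proof}

For each $\sigma$ and each $e$ with $h_\sigma(e)>0$, fix a {\em greedy walk} that starts with $e$ and repeatedly moves to a successor as in (ii).
It repeats no edge and ends with a sink. There are at most $M^2$ greedy walks, and they do not depend on the sets $U_a$.
For $0<a<L$, the set $U_a$ misses a given edge-set $P$ with $\pi(P) \geq D_a$ with probability at most $e^{-\lambda}$.
Hence with probability at least $3/4$, both (\ref{e:size}) and the following hold:
\begin{equation} \label{e:hit}
\mbox{for $1 \leq a \leq L$, every prefix $P$ of a greedy walk that avoids $U_a$ has $\pi(P) \leq D_a$.}
\end{equation}
We assume this from now on.
The same argument with $c/\tau$ in place of $\pi$ shows that there exist subsets
$U'_0=H,U'_1,\ldots,U'_L=\emptyset$ of $H$ that satisfy the analogues of (\ref{e:size}) and (\ref{e:hit}).

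We now select a subgraph $K$ of the hub graph, ignoring the coordinate $j$ for the moment.
Start with the hubs $(e,0,0)$, $e \in H$.
Whenever $K$ has a hub $(e,a,b)$ such that $e$ is not a sink and $h_\sigma(e)>0$ for some $\sigma$, add the following links and their heads.
\begin{itemize}
\item
For each $\sigma$ with $h_\sigma(e)>0$, take the first edge of its greedy walk from $e$, possibly $e$ itself,
that is a sink or belongs to $U_{a+1} \cup U'_{b+1}$. Let $F$ be the set of these edges.
For each $f \in B(F)$ add one jump. It leads to $(f,0,b+1)$ if $f \in U'_{b+1}$;
otherwise to $(f,a+1,b)$ if $f \in U_{a+1}$; and otherwise, when $f$ is a sink, to $(f,0,0)$.
\item
If $e \notin U_{a+1} \cup U'_{b+1}$, let $F'$ be the set of successors of $e$, and add a step to $(f,0,0)$ for each $f \in B(F')$.
\end{itemize}
All these links exist, because by (\ref{e:hit}) and its analogue a prefix that avoids $U_{a+1} \cup U'_{b+1}$ has length at most $2$.

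At most $2k$ links of $K$ leave any hub. For given $a,b$, the number of hubs $(e,a,b)$ in $K$ is at most $|U_a|$.
It is also at most $k^a|U'_b|$: for $a=0$ we have $e \in U'_b$,
and for $a>0$ such a hub is entered only by a jump from a hub $(e',a-1,b)$. Summing over $a$ and $b$,
\begin{equation} \label{e:total}
\sum_{\alpha \in K} c(\alpha) = O(L^3 \lambda k^L q) \cdot \tau, \qquad
\sum_{\alpha \in K} \risk(\alpha) = O(L^3 \lambda k^2 q) \ .
\end{equation}

The route of $\sigma$ starts at $(e_{t_\sigma},0,0)$ and ends on reaching a sink.
At a hub $(e,a,b)$ it examines the jump to an edge $f \in B(F)$ that maximizes $h_\sigma$.
If this jump is not blocked for $\sigma$, the route follows it.
This is always so when $e \in U_{a+1} \cup U'_{b+1}$, since then $f=e$ and the path is empty.
If the jump is blocked, the route follows the step to an edge $f \in B(F')$ that maximizes $h_\sigma$.
By Lemma~\ref{l:height}, whenever $e \notin U_{a+1} \cup U'_{b+1}$ we get $h_\sigma(f) \geq 2h_\sigma(e)$ in both cases.
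In particular $h_\sigma$ stays positive, so no step on the route is blocked.

Every jump, except possibly the last one, increases the pair $(b,a)$ lexicographically.
Thus there are at most $L^2$ consecutive jumps.
No hub is repeated, since every link either doubles $h_\sigma$, or keeps $e$ and increases $(b,a)$.
Hence the steps on the route are caused by distinct links of $K$ that are blocked for $\sigma$.
By (\ref{e:total}) and Markov's inequality, at least $N/2$ demands have $O(L^3\lambda k^2q)$ blocked links in $K$.
Their routes have $O(L^5 \lambda k^2 q)$ hubs, which is at most $Q$. Keep only these routes.
Then (R1) follows from (\ref{e:total}).
Finally, give each hub on these routes the coordinate $j$ for which (R2) holds.
This proves Theorem~\ref{t:hubs}.

\section{Proof of Theorem~\ref{t:serve}} \label{s:serve}

The algorithm builds an edge-set $I$, initially empty.
Let $X_\sigma$ be the set of nodes that cannot reach $s$ in $(J \cup I) \setminus S_\sigma$. It shrinks as $I$ grows.
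The algorithm will {\em abandon} a few demands.
A demand is {\em open} if $t_\sigma \in X_\sigma$ and it has not been abandoned.
We say that a hub lies in a set of nodes if its position does.
When a routing exists we fix one, with union $R$; it is used only in the analysis.

The first lemma says that a node which is a useful destination for one demand is often useful for another.
For arbitrary cuts of size $k$, the related anti-isolation lemma \cite{PW} has a bound exponential in $k$.
The bound below is linear because our cuts are minimum cuts.

\begin{lemma} \label{l:exchange}
Let $\sigma_1,\ldots,\sigma_m$ be open demands, let $X_a=X_{\sigma_a}$, and let $u_a \in V \setminus X_a$.
Then $u_b \notin X_a$ for at least $m^2/(4k)$ ordered pairs $(a,b)$.
In particular, some $u_b$ lies outside $X_a$ for at least $m/(4k)$ indices $a$.
\end{lemma}
\begin{proof}
Let $d(Z)$ be the number of edges of $J \cup I$ that leave $Z$. We have $d(X_a)=\ell$.
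If $s \notin Z$ then $d(Z \cup X_a) \geq \ell$, since $X_a$ contains a terminal.
Submodularity thus gives $d(Z \cap X_a) \leq d(Z)$.
So for non-empty index sets $A$, the sets $Z(A)=\bigcap_{a \in A}X_a$ satisfy $d(Z(A)) \leq \ell$,
and $d(Z(A))$ does not decrease when an index is removed from $A$.

We claim that no set $A$ of $2k$ indices has $u_b \in X_a$ for all distinct $a,b \in A$.
Suppose otherwise. As long as removing some index increases $d(Z(A))$, remove it.
This happens at most $\ell$ times, so at the end $|A| \geq k+1$.
Let $Z=Z(A)$ and $Z_a=Z(A \setminus \{a\})$ for $a \in A$.
Then $d(Z_a)=d(Z)$, and the sets $Z_a \setminus Z$ are pairwise disjoint.
The node $u_a \in Z_a$ has a path to $s$ that avoids $X_a$, and hence avoids $Z$.
So some edge leaves $Z_a$ but not $Z$.
Since $d(Z_a)=d(Z)$, some edge leaves $Z$ but not $Z_a$, and its head lies in $Z_a \setminus Z$.
These edges are distinct for distinct $a$, which gives the contradiction $|A| \leq d(Z) \leq \ell$.

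Join distinct indices $a,b$ if $u_b \notin X_a$ or $u_a \notin X_b$.
This undirected graph has no independent set of size $2k$, so by Tur\'{a}n's Theorem it has at least $m^2/(4k)-m/2$ edges.
Adding the $m$ pairs $(a,a)$ gives the bound.
\end{proof}

Using this lemma, short paths can be merged into a structure that is nearly a forest.
The construction is in the spirit of Zelikovsky's height reduction \cite{Z}.

\begin{lemma} \label{l:bundle}
Suppose that each of $m$ open demands $\sigma$ is given a subpath $P_\sigma$ of its route that has at least one link and ends outside $X_\sigma$.
Then at least $m/Q$ of these demands, the {\em survivors}, can be given walks $W_\sigma$ in $R$ such that:
\begin{itemize}
\item[{\em (i)}] $W_\sigma$ has at most $Q^2$ links, has the same first link as $P_\sigma$, and ends outside $X_\sigma$.
\item[{\em (ii)}] Every later link of $W_\sigma$ is a non-first link of one of the given paths.
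\item[{\em (iii)}] Survivors with the same first link have the same walk.
\item[{\em (iv)}] Every link is the first link of at most $Q^2$ distinct suffixes of the walks.
\end{itemize}
\end{lemma}
\begin{proof}
We move the demands through $R$ in groups. Each group has a {\em plan}, which is a suffix of one of the given paths.
The plan starts at the current hub of the group and ends outside $X_\sigma$ for all its members $\sigma$.
Groups that stand at the same hub can be {\em merged}.
By Lemma~\ref{l:exchange}, one of their plans ends outside $X_\sigma$ for at least a $1/(4k)$ fraction of all their members.
These members form a new group with this plan, and the others are dropped.

Initially each demand is a group with plan $P_\sigma$. It traverses its first link, and groups that traversed the same link are merged.
Then we perform $L$ rounds. A hub is {\em busy} in a round if it lies on the plans of at least $Qq$ unfinished groups.
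Each unfinished group follows its plan to the first busy hub; if there is none, it follows the whole plan and finishes.
Then unfinished groups at the same hub are merged.

A plan has at most $Q$ hubs, so each round reduces the number of unfinished groups by a factor of at least $q$.
Since $m<q^L$, all groups finish. At least $m/(4k)^{L+1} \geq m/Q$ demands survive,
and $W_\sigma$ is the walk that $\sigma$ traversed. It has at most $LQ+1 \leq Q^2$ links.
Survivors that were once in the same group have the same walk from that point on.
In a round, fewer than $Qq$ groups traverse any given link, since its tail is not busy.
So a link starts at most $LQq+1 \leq Q^2$ distinct suffixes.
\end{proof}

We search for such walks with the algorithm of Charikar et al.\ \cite{CC}; see \cite{HRZ} for the height reduction bound on which it relies.

\begin{fact}[\cite{CC}] \label{f:dst}
Given a weighted directed graph of size $m$, a root, a set of terminals, and integers $p$ and $L$,
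one can find in time $m^{O(L)}$ a tree that connects $p$ terminals to the root, if there is one,
whose weight is $O(L^3p^{1/L})$ times the minimum.
\end{fact}

\begin{definition}
A {\em rule} specifies a set of {\em allowed} links, a subset of them called {\em charged}, and a number $\rho>0$.
A {\em client} specifies a set of pairs $(\alpha,u)$, where $\alpha$ is a link and $u \in V$.
It {\em accepts} a walk if the first link and the final position of the walk form one of its pairs.
An {\em offer} for $p$ clients consists of an accepted walk for each of $p$ distinct clients, such that:
\begin{itemize}
\item each walk has at most $Q^2$ links, and its non-first links are allowed;
\item the set of links used has total cost at most $Q^5\tau$;
\item the set of charged links used as non-first links has total risk at most $Q^4\rho$.
\end{itemize}
To {\em buy} an offer is to add the edges of its walks to $I$,
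and to abandon every open demand for which a link in the last set is blocked.
This abandons at most $Q^4\rho N$ demands.
\end{definition}

\begin{lemma} \label{l:offer}
Given a rule, $M^{O(1)}$ clients, and $p \leq N$, there is a search that runs in time $M^{O(L)}$ and either returns an offer for $p$ clients or fails.
It does not fail if both of the following hold:
\begin{itemize}
\item[{\em (i)}] The charged links of $R$ have total risk at most $\rho$.
\item[{\em (ii)}] Some $p$ clients accept walks produced by one application of Lemma~\ref{l:bundle} to paths whose non-first links are allowed.
\end{itemize}
\end{lemma}
\begin{proof}
Build a graph with a root and a node $[x,a,u]$ for each hub $x$, each $0 \leq a \leq Q^2$, and each $u \in V$.
Here $a$ is the number of links that remain to be traversed and $u$ is the final position.
Join $[x,0,\pos(x)]$ to the root by an edge of weight zero.
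For each allowed link $\alpha=xy$, add edges from $[x,a,u]$ to $[y,a-1,u]$ of weight $c(\alpha)/(Q\tau)$,
plus $\risk(\alpha)/\rho$ if $\alpha$ is charged.
For every link $\alpha=xy$, add also {\em entry nodes} $[\alpha,a,u]$, each with an edge to $[y,a-1,u]$ of weight $c(\alpha)/(Q\tau)$.
Each client is a terminal, with edges of weight zero to the entry nodes $[\alpha,a,u]$ of its pairs $(\alpha,u)$.
Apply Fact~\ref{f:dst}. A tree of weight at most $Q^4$ yields an offer; if none is returned, the search fails.

Suppose that (i) and (ii) hold. The accepted walks connect $p$ terminals to the root.
Each of their distinct suffixes accounts for at most one edge that leaves an entry node, and at most one other edge of positive weight.
By Lemma~\ref{l:bundle}(iv), (R1), and (i), the total weight is at most $3Q^2$.
The ratio in Fact~\ref{f:dst} is $O(L^3q)$, which is at most $Q$, so the tree found has weight at most $3Q^3 \leq Q^4$.
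\end{proof}

For a class $\kappa=(r,j)$ let
$$w(\kappa)=Nr/j, \qquad \psi(\kappa)=w(\kappa) \cdot r^{1/i} \ .$$
The {\em class of a link} is the class of its tail.
By (R2), $R$ has at most $QN/j$ hubs of class $\kappa$. Thus by (R1) and (H2),
\begin{equation} \label{e:risk}
\mbox{$R$ has at most $Q^2N/j$ links of class $\kappa$, and their total risk is at most $Q^3w(\kappa)$.}
\end{equation}
Let
$$\theta=Q^{19i}, \qquad \omega=\frac{1}{Q^{22}\theta} \ .$$
Call $\kappa$ {\em light} if $\psi(\kappa)<\omega q^{-i}$, and {\em heavy} otherwise.
Since $q^{-i} \leq r^{1/i} \leq 1$, a light class has $w(\kappa)<\omega$, and a heavy class has $w(\kappa) \geq \omega q^{-i}$.

The two kinds of classes are treated differently.
Light links are blocked for so few demands that we can afford to abandon these demands.
A heavy class has so few hubs that we can afford to buy walks from all of them.
Such walks may be blocked, but for a typical demand $\sigma$ this happens at few hubs.
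We record their positions in a set $A_\sigma$ of {\em marked} nodes, from which $\sigma$ is later treated individually.
Initially $A_\sigma=\{t_\sigma\}$.

The algorithm performs $17Q$ iterations. Each runs Phase~1 once for every heavy class, and then runs Phase~2.

\vspace{0.3cm}

\noindent
{\bf Phase~1, for a heavy class $\kappa=(r,j)$} \\
Use the following rule. A link of class $\kappa'=(r',j')$ is allowed if $\psi(\kappa') \leq \psi(\kappa)$,
and is charged if also $r'>\theta r$. Let $\rho=w(\kappa)/Q^{15}$,
$p=\lceil N/(jQ^5) \rceil$, and $g=\lceil j/Q^7 \rceil$.

Let $\Omega$ be the set of pairs $(\sigma,x)$ such that $\sigma$ is open and $x$ is a hub of class $\kappa$ in $X_\sigma \setminus A_\sigma$.
A pair is removed from $\Omega$ as soon as it stops satisfying this condition. While $\Omega \neq \emptyset$, do the following.
\begin{enumerate}
\item
Set $\Omega'=\emptyset$. The clients are the hubs of class $\kappa$.
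Hub $x$ accepts a walk from $x$ with final position $u$ if $u \notin X_\sigma$ for at least $g$ pairs $(\sigma,x) \in \Omega \setminus \Omega'$.
Search for an offer for $p$ clients. Record it without buying it, and for each of its $p$ hubs add exactly $g$ such pairs to $\Omega'$.
Repeat the search until it fails.
\item
If $|\Omega'|<|\Omega|/2$, then {\em discard} the pairs in $\Omega \setminus \Omega'$.
\item
Otherwise, say that an offer {\em hits} $(\sigma,x) \in \Omega$ if it has a walk for client $x$ that ends outside $X_\sigma$.
Among the offers just recorded, choose one that hits the most pairs.
Add $\pos(x)$ to $A_\sigma$ for each pair $(\sigma,x)$ that it hits, and buy it.
\end{enumerate}

\noindent
{\bf Phase~2} \\
Use the rule in which exactly the links of light classes are allowed, all of them are charged, and $\rho=Q^4\omega$.
The clients are the open demands.
Demand $\sigma$ accepts a walk that starts in $A_\sigma \cap X_\sigma$, ends outside $X_\sigma$, and whose first link is not blocked for $\sigma$.
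Repeatedly search for an offer for $\lceil N/Q^4 \rceil$ clients and buy it, until the search fails.

\vspace{0.3cm}

Both rules satisfy condition~(i) of Lemma~\ref{l:offer}, by (\ref{e:risk}) and (H1).
In Phase~2 this is because light classes have $w<\omega$.
In Phase~1, a charged class $\kappa'$ has $w(\kappa') \leq w(\kappa)(r/r')^{1/i}<w(\kappa)/Q^{19}$.

\begin{lemma} \label{l:cost}
Whether or not a routing exists, the algorithm runs in time $M^{O(L)}$, buys edges of total cost at most $Q^{20i+38}\tau$,
and abandons at most $N/8$ demands.
\end{lemma}
\begin{proof}
Consider one execution of Phase~1, for a class $\kappa=(r,j)$ with $\nu \leq Q/r$ hubs.
Suppose that step~3 is reached with $m$ recorded offers, of which $m_x$ have a walk for the hub $x$.
Then $\sum_x m_x=pm$ and $|\Omega'|=gpm$.
Apply Lemma~\ref{l:exchange} to the $gm_x$ pairs $(\sigma,x) \in \Omega'$, each with the final position of the walk for which it was added to $\Omega'$.
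Each walk is represented $g$ times, so the recorded offers make at least $gm_x^2/(4k)$ hits on these pairs.
By the Cauchy--Schwarz inequality, the total number of hits is at least $gp^2m^2/(4k\nu)$.
Hence the chosen offer hits at least
$$\frac{p}{4k\nu}|\Omega'| \geq \frac{p}{8k\nu}|\Omega|$$
pairs, and they all leave $\Omega$.
Initially $|\Omega|=M^{O(1)}$, and $p \leq \nu$ if any offer exists.
So this execution buys at most $Q\nu/p \leq Q^7/w(\kappa)$ offers, with at most $Q\nu \leq Q^2/r$ walks in total.

Phase~1 is executed at most $17Q^2 \leq Q^3$ times.
Since $w(\kappa) \geq \omega q^{-i}$ for heavy classes and $q \leq Q$, the total cost of these executions is at most
$$Q^3 \cdot \frac{Q^7q^i}{\omega} \cdot Q^5\tau \leq Q^{20i+37}\tau \ .$$
One execution abandons at most $(Q^7/w(\kappa)) \cdot Q^4 \cdot (w(\kappa)/Q^{15}) \cdot N=N/Q^4$ demands,
so together they abandon at most $N/Q$.

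For Phase~2, consider $\Phi=\sum |A_\sigma \cap X_\sigma|$, where the sum is over the open demands. Initially $\Phi=N$.
Suppose that a walk bought in Phase~1 hits $(\sigma,x)$.
If none of its links is blocked for $\sigma$, then $\pos(x)$ leaves $X_\sigma$.
If a charged link is blocked, then $\sigma$ is abandoned.
So this hit increases $\Phi$ only if an uncharged link is blocked for $\sigma$.
The uncharged links of the walk, which include the first one, have risk at most $Q\theta r$ each.
Thus one walk increases $\Phi$ by at most $Q^3\theta rN$,
and the total increase over the algorithm is at most $Q^8\theta N$.

When an offer is bought in Phase~2, each of its clients $\sigma$ is either abandoned or has no blocked link on its walk.
In the latter case the start of the walk leaves $X_\sigma$.
In both cases the contribution of $\sigma$ to $\Phi$ decreases, so $\Phi$ decreases by at least $N/Q^4$.
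Hence all executions of Phase~2 together buy at most $Q^4(1+Q^8\theta) \leq Q^{13}\theta$ offers.
They cost at most $Q^{18}\theta\tau$, and abandon at most $Q^{13}\theta \cdot Q^8\omega N=N/Q$ demands.

Adding the two phases gives the bounds on the cost and on the abandoned demands.
Every successful search in step~1 enlarges $\Omega'$, and every pass through steps 1--3 shrinks $\Omega$.
As $Q \leq M$, the total number of searches is $M^{O(i)}$, which gives the running time.
\end{proof}

\begin{lemma} \label{l:progress}
If a routing exists, then at the end fewer than $N/4$ of the demands that have routes are open.
\end{lemma}
\begin{proof}
With respect to $\sigma$, a hub has one of three {\em states}:
it lies in $X_\sigma \setminus A_\sigma$, in $X_\sigma \cap A_\sigma$, or outside $X_\sigma$.
Its state can only move forward in this order.
Say that $\sigma$ {\em advances} in an iteration if it stops being open, or if some hub on its route changes state.
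A demand advances at most $2Q+1$ times.
We will show that in each iteration all but at most $N/8$ of the open demands with routes advance.
This proves the lemma, since otherwise there would be at least $17QN/8>(2Q+1)N$ advances.

Consider an open demand $\sigma$ with a route, at the beginning of an iteration.
The route starts in $A_\sigma \cap X_\sigma$ and ends outside $X_\sigma$.
So it has a subpath $x_0,x_1,\ldots,x_m$ with $m \geq 1$, where $x_0$ lies in $A_\sigma \cap X_\sigma$,
the inner hubs lie in $X_\sigma \setminus A_\sigma$, and $x_m$ lies outside $X_\sigma$.
If all inner hubs have light classes, let $P_\sigma$ be this subpath, and assign $\sigma$ to Phase~2.
Otherwise, let $x_a$ be an inner hub whose class $\kappa$ maximizes $\psi$; this class is heavy.
Let $P_\sigma=x_a,\ldots,x_m$, assign $\sigma$ to $\kappa$, and call $(\sigma,x_a)$ the {\em pair of} $\sigma$.
In both cases the non-first links of $P_\sigma$ are allowed by the corresponding rule,
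and $P_\sigma$ ends outside $X_\sigma$ throughout the iteration.

Suppose that at least $N/Q^3$ demands assigned to Phase~2 do not advance.
Apply Lemma~\ref{l:bundle} to their paths at the time of the last search of Phase~2.
There are at least $N/Q^4$ survivors, and each accepts its own walk.
By Lemma~\ref{l:offer} this search does not fail, a contradiction.

Now let $\sigma$ be assigned to $\kappa=(r,j)$.
If $\sigma$ does not advance, then its pair belongs to $\Omega$ when Phase~1 for $\kappa$ starts, and can leave $\Omega$ only by being discarded.
Step~2 discards pairs at most $Q$ times in this execution, since each time $|\Omega|$ is halved.
We claim that each time, fewer than $N/Q^3$ of the demands assigned to $\kappa$ have their pairs discarded.

Suppose otherwise, and apply Lemma~\ref{l:bundle} to the paths of these demands at the time of the preceding failed search.
There are at least $N/Q^4$ survivors, and their first links have class $\kappa$.
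Call a link {\em popular} if it is the first link of at least $j/Q^7$ survivors.
By (\ref{e:risk}), at most $N/Q^5$ survivors have an unpopular first link, so at least $N/(2Q^4)$ have a popular one.
By (R2), the popular links have at least $N/(4jQ^4) \geq N/(jQ^5)$ distinct tails, and hence at least $p$.
By parts (i) and (iii) of Lemma~\ref{l:bundle}, the tail of a popular link accepts the common walk of its survivors,
since there are at least $g$ of them and their pairs are in $\Omega \setminus \Omega'$.
By Lemma~\ref{l:offer} the search does not fail, a contradiction.

There are at most $Q$ classes, so at most $(Q^2+1)N/Q^3 \leq N/8$ open demands with routes fail to advance.
\end{proof}

At least $N/2$ demands have routes. At the end fewer than $N/4$ of them are open, and at most $N/8$ are abandoned.
The others, at least $N/8$ in number, are served by $I$.
This proves Theorem~\ref{t:serve}, and with it Theorem~\ref{t:main}.

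\end{document}
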